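# Uniqueness at the Uniqueness Threshold Depends on the Generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a nonamenable group that has a Cayley graph with $p_u<1$. We show that $\Gamma$ has a Cayley graph on which Bernoulli bond percolation has infinitely many infinite clusters at $p_u$. Planar Cayley graphs of hyperbolic surface groups have a unique infinite cluster at $p_u$, so the number of infinite clusters at $p_u$ is not determined by the group. The proof treats the boundaries between clusters as a sparse random set, and examines it with entropy and Peierls estimates.

## §1. Introduction

Keep each edge of an infinite connected graph with probability $p$, independently of the others. The edges kept are **open**, the components they form are **clusters**, and the process is **Bernoulli($p$) bond percolation**. On a transitive graph, the number of infinite clusters is a.s. a constant, equal to $0$, $1$ or $\infty$ (Newman and Schulman (1981)). One writes $p_c$ for the infimum of those $p$ for which this number is positive. The **uniqueness threshold** $p_u$ is the infimum of those $p$ for which it is $1$.

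Benjamini and Schramm (1996) asked what happens at $p_u$ itself. On nonamenable graphs, both answers occur. The infinite cluster is unique when $p_u=1$, and also on planar transitive graphs with one end (Benjamini and Schramm (2001)). Uniqueness fails for products (Schonmann (1999), Peres (2000)), for Kazhdan groups (Lyons and Schramm (1999a)), and for further groups found by Gaboriau and Tucker-Drob (2016). More recently, Hutchcroft and Pan (2024) proved that it fails for groups having an amenable $wq$-normal subgroup of exponential growth. Each of these nonuniqueness theorems relies on some special algebraic structure.

Hutchcroft and Pan point out that it is not known whether the answer for a Cayley graph depends on the generators. They also observe that in all examples analyzed, uniqueness holds at $p_u$ exactly when the first $\ell^2$-Betti number is positive. We show that the answer does depend on the generators, already for surface groups.

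**Example 1.1.** Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $2$, and let $G$ be its standard Cayley graph. This graph is planar. By Benjamini and Schramm (2001), $p_u(G)<1$ and there is a unique infinite cluster at $p_u(G)$.

**Example 1.2.** Keep the same group, but take as generators all nontrivial elements of word length at most $k$. For every large $k$, the resulting Cayley graph has infinitely many infinite clusters at its uniqueness threshold (see Example 3.7). The first $\ell^2$-Betti number of $\Gamma$ is $2$.

The second example is an instance of a general theorem. Its terms are defined in §2.

**Theorem 1.3.** *Let $G$ be a nonamenable graph with a closed transitive unimodular group $\Gamma$ of automorphisms, and suppose that $p_u(G)<1$. Then one can add finitely many $\Gamma$-orbits of edges to $G$ so that on the resulting graph $H$, Bernoulli bond percolation with parameter $p_u(H)$ has infinitely many infinite clusters a.s.*

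If $G$ is a Cayley graph of $\Gamma$, then so is $H$. A finitely generated nonamenable group has one end or infinitely many. In the latter case $p_u=1$, whereas $p_u<1$ for finitely presented groups with one end (Babson and Benjamini (1999)). We therefore obtain the following.

**Corollary 1.4.** *A finitely generated nonamenable group has uniqueness at $p_u$ on all its Cayley graphs iff all of them have $p_u=1$. For a finitely presented nonamenable group, this happens iff the group has infinitely many ends.*

**Example 1.5.** Lyons, Peres, and Schramm (2006) proved that the free minimal spanning forest is connected on nonamenable planar transitive graphs with one end. They also proved that on a nonamenable Cayley graph, its connectedness implies uniqueness at $p_u$. Hence this forest is connected in Example 1.1, but not in Example 1.2. For the free *uniform* spanning forest, dependence on the generators was discovered by Pete and Timár (2022).

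Hutchcroft and Pan conjecture that vanishing of the Betti number characterizes a strong form of nonuniqueness, which involves all Cayley graphs at once. Our results do not decide that conjecture.

The proof runs as follows. If uniqueness held at $p_u$, then slightly below $p_u$ the boundaries between infinite clusters would form a set $W$ of very small density. We equip $W$ with a scenery that records, roughly, where the information that puts a vertex in $W$ is stored. This scenery seldom changes between nearby vertices, and it follows, by a mass-transport identity (Lemma 3.2) that we derive from the stationarity theorem of Lyons and Schramm (1999b), that infinite components of $W$ contain arbitrarily large connected sets with small boundary. A Peierls estimate rules out such sets when there are many long edges. The remaining finite components are too sparse to destroy long-range order, which gives uniqueness below $p_u$, a contradiction.

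Several ingredients have precedents. Approaching $p_u$ from below is the strategy of Lyons and Schramm (1999a) and of Gaboriau and Tucker-Drob (2016). Pak and Smirnova-Nagnibeda (2000) changed generators to obtain $p_c<p_u$, and we select generators as Thom (2015) does. Lemma 3.3 is a quantitative variant of a theorem of Frączyk (2025), who used entropy weights on the coordinates to show that sparse factors of i.i.d. on exact groups are nearly hyperfinite. For related entropy inequalities, see Csóka, Harangi, and Virág (2020). We prove the variant in full.

## §2. Definitions

Throughout, $G=(V,E)$ is a connected simple graph of finite degree $d$, with distance $\operatorname{dist}$ and a fixed vertex $o$. The group $\Gamma$ is a closed transitive group of automorphisms of $G$. It is **unimodular**, meaning that its left Haar measure is also right invariant. A finitely generated group acting on its Cayley graph is an example. "Invariant" always refers to $\Gamma$.

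We write $A_G$ for the adjacency matrix. Norms of matrices are operator norms on $\ell^2(V)$. We assume that $G$ is **nonamenable**, which is equivalent to $\rho:=\|A_G\|/d<1$. In particular, $d\ge3$.

Let $\xi=(\xi_i)_{i\in V\times\mathbb N}$ be independent uniform signs. A **factor** is a measurable $\Gamma$-equivariant function of $\xi$. The signs at $x$ provide independent uniform $[0,1]$ variables $\lambda_0(x),\lambda_1(x),\dots$. They also provide independent uniform labels for the edges of any invariant locally finite graph on $V$. Namely, if $\lambda_0(x)<\lambda_0(y)$, give the edge $[x,y]$ the label $\lambda_j(x)$, where $j\ge1$ is the rank of $\lambda_0(y)$ among the neighbors of $x$. The set $\omega_p$ of edges with label less than $p$ is then both a Bernoulli($p$) percolation and a factor.

Suppose that $J$ is an invariant graph on $V$. For $F\subseteq W\subseteq V$, put
$$
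\partial_WF:=\{x\in F:\ x\text{ has a $J$-neighbor in }W\setminus F\}.
$$
If $\mathcal P$ is a partition, then $\mathcal P(x)$ denotes the part containing $x$.

The following consequence of the Mass-Transport Principle is the main theorem of Lyons and Schramm (1999b), in the transitive case.

**Theorem 2.1.** *Suppose that a random transition matrix on $V$, a random stationary measure $\nu$ for it, and a random scenery are jointly invariant. Bias their law by $\nu(o)$ and run the Markov chain $w$ from $o$. Then the time shift of $w$ preserves the measure of every $\Gamma$-invariant event.*

Let $\tau_p(x,y)$ be the probability that $x$ and $y$ lie in one cluster. We use two more known facts.

**Theorem 2.2.** *On a connected locally finite graph with a closed transitive unimodular group of automorphisms, Bernoulli($p$) percolation has a unique infinite cluster a.s. iff $\inf_{x,y}\tau_p(x,y)>0$.*

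One direction is Harris's inequality. The other is Theorem 4.1 of Lyons and Schramm (1999a), whose proof also uses a stationary walk.

**Lemma 2.3.** *If every finite set $F$ of vertices of a graph is left by at least $h|F|$ edges, then $p_c\le 1/(1+h)$.*

See Benjamini and Schramm (1996) or Chapter 6 of Lyons and Peres (2016).

## §3. Proofs

We prove a statement that specifies which edges may be added. A **kernel of range $k$**, where $k\ge1$, is a nonzero symmetric invariant matrix $R:V\times V\to\{0,1\}$ that vanishes when $\operatorname{dist}(x,y)>k$. Let $N$ be the number of ones in a row. Form $H(R)$ from $G$ by joining distinct vertices $y$ and $z$, if they are not already adjacent, whenever
$$
R(x,z)=1\quad\text{for some $x$ with }\operatorname{dist}(x,y)\le1 .
$$
The endpoints of any edge of $H(R)$ are at distance at most $k+1$ in $G$.

**Theorem 3.1.** *Suppose that $p_u(G)<1$. There is $c=c(G)>0$ with the following property. If $R$ is a kernel of range $k$ and $\|R\|\le cN/k$, then $H(R)$ has infinitely many infinite clusters a.s. at its uniqueness threshold.*

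To deduce Theorem 1.3, consider $K:=(A_G/d)^k$. Its rows sum to $1$, and its nonzero entries lie in $[d^{-k},d^{-1}]$. For some $j\in\{1,\dots,k\}$, the entries in $[d^{-j},d^{1-j})$ therefore contribute at least $1/k$ to each row sum. Let $R$ be the indicator of these entries. Then $Nd^{1-j}\ge1/k$ and $R\le d^jK$ entrywise, so
$$
\|R\|\le d^j\rho^k\le dk\rho^kN .
$$
This is at most $cN/k$ for large $k$.

We begin the proof of Theorem 3.1 with three lemmas that do not involve percolation. In them, $J$ is any invariant graph on $V$ of finite degree $D\ge1$. Given a random set $W$, we write $\widehat{\mathbf P}:=\mathbf P[\,\cdot\mid o\in W]$.

**Lemma 3.2.** *Let $W\subseteq V$ be a random set with $\mathbf P[o\in W]>0$. Let $\mathcal P$ be a partition of $W$ into $J$-connected cells, and let $M\subseteq W$ meet each cell in a finite set. If $(W,\mathcal P,M)$ is invariant, then*
$$
\widehat{\mathbf P}[o\in M]=\widehat{\mathbf E}\left[\frac{|M\cap\mathcal P(o)|}{|\mathcal P(o)|}\right],
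$$
*and a.s. no infinite cell meets $M$.*

*Proof.* We use a delayed walk, as in Häggström (1997). It moves to each $J$-neighbor in its current cell with probability $1/(D+1)$, and otherwise stays where it is. Off $W$, it never moves. The measure $\nu:=\mathbf 1_W$ is stationary. Theorem 2.1, with scenery $\mathbf 1_M$, gives
$$
\widehat{\mathbf P}[w(n)\in M]=\widehat{\mathbf P}[o\in M]\qquad\text{for all }n .
$$
Given the environment, the walk is symmetric, irreducible and aperiodic on $\mathcal P(o)$. Its chance of being at any given vertex of that cell thus tends to $1/|\mathcal P(o)|$, which is $0$ for an infinite cell. Bounded convergence yields the identity. For the last assertion, apply the identity to the part of $M$ that lies in infinite cells. ∎

The next lemma supplies the scenery that seldom changes.

**Lemma 3.3.** *Let $W\subseteq V$ be a factor with $\epsilon:=\mathbf P[o\in W]\in(0,1)$. There is a random partition $\mathcal Q$ of $V$ into finite sets, jointly invariant with $\xi$, such that for all $x,y$,*
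$$
\mathbf P\big[x,y\in W,\ \mathcal Q(x)\ne\mathcal Q(y)\big]\le\frac{15\,\epsilon}{\sqrt{\log(1/\epsilon)}} .
$$

*Proof.* Put $\ell:=\log(1/\epsilon)$ and $\mathcal A_x:=\{x\in W\}$. Assume first that for some $n$, each $\mathcal A_x$ depends only on the signs indexed by
$$
I_{x,n}:=\{(v,j):\ \operatorname{dist}(x,v)\le n,\ j\le n\}.
$$

Order $V\times\mathbb N$ by means of new independent uniform variables, and condition on this order $\prec$. Suppose that $\mathcal A$ is an event of positive probability determined by the signs in a finite index set $I$. On $\mathcal A$, define
$$
u^{\mathcal A}_i:=\mathbf E\big[\xi_i\ \big|\ \mathcal A,\ (\xi_j)_{j\in I,\,j\prec i}\big]\qquad(i\in I),
$$
and put $u_i^{\mathcal A}:=0$ for $i\notin I$. (This is a discrete version of the Föllmer drift.) By independence, enlarging $I$ does not change $u^{\mathcal A}$. Multiplying successive conditional probabilities gives
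$$
\prod_i\big(1+u^{\mathcal A}_i\xi_i\big)=1/\mathbf P[\mathcal A]\qquad\text{on }\mathcal A. \tag{3.1}
$$

Let $\mathcal B\subseteq\mathcal A$ be another such event. Divide (3.1) for $\mathcal B$ by (3.1) for $\mathcal A$, take logarithms, and take the expectation given $\mathcal B$. The $i$th term is the expected relative entropy of a sign of mean $u_i^{\mathcal B}$ with respect to a sign of mean $u_i^{\mathcal A}$. By Pinsker's inequality, that relative entropy is at least $(u_i^{\mathcal B}-u_i^{\mathcal A})^2/2$. Hence
$$
\mathbf E\big[\|u^{\mathcal B}-u^{\mathcal A}\|_2^2\ \big|\ \mathcal B\big]\le2\log\frac{\mathbf P[\mathcal A]}{\mathbf P[\mathcal B]} . \tag{3.2}
$$

Write $u^x:=u^{\mathcal A_x}$. We first show that this vector is usually long. By (3.1), on $\mathcal A_x$ we have $u^x\ne0$ and
$$
\ell\le\sum_iu^x_i\xi_i=\|u^x\|_2^2+\sum_iu^x_i(\xi_i-u^x_i).
$$
Given $\mathcal A_x$, the last sum is a sum of martingale differences. Its second moment is at most $\mathbf E[\|u^x\|_2^2\mid\mathcal A_x]$, which is at most $2\ell$ by (3.2) with $\mathcal A$ the whole space. Chebyshev's inequality gives
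$$
\mathbf P\big[\|u^x\|_2^2<\ell/2\ \big|\ \mathcal A_x\big]\le8/\ell . \tag{3.3}
$$

Next we show that $u^x$ and $u^y$ are close. Let $\mathcal B:=\mathcal A_x\cap\mathcal A_y$ and $t:=\mathbf P[\mathcal B]/\epsilon$. We may assume that $t>0$. Comparing both vectors with $u^{\mathcal B}$ by (3.2), we get
$$
\mathbf E\big[\|u^x-u^y\|_2\,;\,\mathcal B\big]\le2\epsilon t\sqrt{2\log(1/t)}\le2\epsilon . \tag{3.4}
$$

We now convert the vectors into colors by a standard coupling (see Angel and Spinka (2019)). Let $T_i$ be new independent exponential variables of mean $1$. For $x\in W$, let $\Upsilon(x)$ be the index $i$ that minimizes $T_i/(u^x_i)^2$. Since $\Upsilon(x)\in I_{x,n}$, each color is used only finitely often. Let $\mathcal Q$ consist of the color classes and of the singletons outside $W$.

Condition on $\xi\in\mathcal B$, and write $a_i:=(u_i^x)^2$ and $b_i:=(u_i^y)^2$. If $a_ib_i>0$, then $\Upsilon(x)=\Upsilon(y)=i$ with probability
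$$
\Big(\sum_j\max\{a_j/a_i,\ b_j/b_i\}\Big)^{-1}\ge\frac{\min\{a_i,b_i\}}{\sum_j\max\{a_j,b_j\}} .
$$
The colors therefore differ with probability at most
$$
\frac{\sum_j|a_j-b_j|}{\sum_j\max\{a_j,b_j\}}\le\frac{2\|u^x-u^y\|_2}{\|u^x\|_2},
$$
where we used the Cauchy–Schwarz inequality. Together with (3.3) and (3.4), this gives
$$
\mathbf P\big[\mathcal B,\ \Upsilon(x)\ne\Upsilon(y)\big]\le\epsilon\min\Big\{1,\ \frac8\ell+\frac{4\sqrt2}{\sqrt\ell}\Big\}\le\frac{14\,\epsilon}{\sqrt\ell}.
$$

For a general factor $W$, let $W_n$ be the set of $x$ such that $\mathcal A_x$ has conditional probability greater than $1/2$ given the signs in $I_{x,n}$. This is a factor of the kind just treated, and $\mathbf P[o\in W\triangle W_n]\to0$ by Lévy's zero-one law. Use the partition built for $W_n$. The probability to be estimated is at most the bound for $W_n$ plus $2\mathbf P[o\in W\setminus W_n]$. For large $n$, this is at most $15\epsilon/\sqrt\ell$. ∎

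**Lemma 3.4.** *Let $W$ be a factor with*
$$
\mathbf P[o\in W]\le\epsilon_0:=\exp\big(-(60D)^2\big).
$$
*Suppose that $W$ has an infinite $J$-component with positive probability. Then with positive probability, $o$ lies in arbitrarily large finite $J$-connected sets $F\subseteq W$ satisfying $|\partial_WF|\le|F|/2$.*

*Proof.* Replace $W$ by the union of its infinite components. This is again a factor, of positive density at most $\epsilon_0$, and the boundaries of its subsets are unchanged.

Take $\mathcal Q$ from Lemma 3.3. Call the $J$-components of the sets $W\cap Q$, for $Q\in\mathcal Q$, **tiles**. Summing over the $D$ neighbors of $o$ gives
$$
\widehat{\mathbf P}[o\text{ has a $J$-neighbor in another tile}]\le1/4 . \tag{3.5}
$$

Fix $n$, and mark each vertex of $W$ independently with probability $1/(4n)$. A tile is marked if it contains a marked vertex. The adjacency graph of the tiles is locally finite and has only infinite components, so a.s. each component contains marked tiles. Assign each tile to the nearest marked tile in this graph. Break ties in favor of the marked tile with the smallest minimum of $\lambda_0$.

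If a tile is assigned to a given marked tile, then so is every tile on a shortest path between them. We thus obtain an invariant partition $\mathcal P$ of $W$ into $J$-connected cells, each containing exactly one marked tile.

Apply Lemma 3.2 with $M$ the set of marked vertices. It shows that all cells are finite and that $\widehat{\mathbf E}[1/|\mathcal P(o)|]\le1/(4n)$. Hence
$$
\widehat{\mathbf P}\big[|\mathcal P(o)|\le n\big]\le1/4 .
$$
Apply it again with $M$ the union of the sets $\partial_WF$ over all cells $F$. By (3.5), the $\widehat{\mathbf P}$-expectation of $|\partial_W\mathcal P(o)|/|\mathcal P(o)|$ is at most $1/4$. This ratio therefore exceeds $1/2$ with probability at most $1/2$.

Consequently, with $\widehat{\mathbf P}$-probability at least $1/4$, there is a set of the required kind with more than $n$ vertices. These events depend only on $W$ and decrease with $n$, so their intersection has $\widehat{\mathbf P}$-probability at least $1/4$. ∎

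We return to percolation and fix the constants. Choose $q<1$ for which Bernoulli($q$) percolation on $G$ has a unique infinite cluster. Let $\theta>0$ be the probability that $o$ belongs to it, and put
$$
\eta:=(1-\sqrt q)^d/2 .
$$
Choose $c\in\big(0,1/(12d)\big)$ so small that
$$
d^82^d\exp\big(-1/(96d^2c)\big)\le\eta^2/2 .
$$

Let $R$ be as in Theorem 3.1, and set
$$
H:=H(R),\qquad p_0:=\frac1{8d\|R\|}.
$$
From now on, $J$ joins distinct vertices at distance at most $k+2$ in $G$, so $D\le d^{k+3}$. Since $p_0N\ge k/(8dc)$, our choice of $c$ ensures that
$$
\beta:=D^2\,2^d\exp\big(-p_0N/(12d)\big)\le\eta^2/2 . \tag{3.6}
$$

We also have
$$
p_c(H)<p_0<p_u(H). \tag{3.7}
$$
Indeed, $A_H\le A_G+(I+A_G)R+R(I+A_G)$ entrywise, and $\|R\|\ge1$. Thus $\|A_H\|\le4d\|R\|=1/(2p_0)$. For $p<2p_0$, the function $\tau_p(o,\cdot)\le\sum_np^nA_H^n(o,\cdot)$ is square summable, so Theorem 2.2 gives $p_u(H)\ge2p_0$. On the other hand, $H$ has degree at least $N-1$. Every finite set $F$ is therefore left by at least $(N-1-\|A_H\|)|F|$ edges. Since $N>12d\|R\|$, Lemma 2.3 gives $p_c(H)\le1/(N-4d\|R\|)<p_0$.

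Call a set $Z\subseteq E$ a **wall** if every closed walk in $G$ of length at most $2k+2$ traverses $Z$ an even number of times. For example, the edge boundary in $G$ of any set of vertices is a wall. Write $V(Z)$ for the set of endpoints of edges of $Z$.

All walks in $G$ of length at most $k+1$ between two given vertices traverse a wall $Z$ with the same parity. An edge of $H$ **crosses** $Z$ if this parity is odd for its endpoints. Given a percolation configuration $\omega$ on $H$, call $Z$ **intact** if no open edge crosses it. We need three properties of walls.

**(a)** *The symmetric difference of two intact walls is an intact wall.* This holds because parities add.

**(b)** *If $Z$ is an intact wall, then the edges of $Z$ within any one $J$-component of $V(Z)$ form an intact wall.* Indeed, all the walks in the definitions have diameter at most $k+1$, so none meets two components.

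**(c)** *Let $Z$ be a wall and $X\subseteq V(Z)$ be finite. Let $C(Z,X)$ be the set of edges of $H$ that cross $Z$ and have an endpoint within distance $1$ of $X$. Then*
$$
|C(Z,X)|\ge N|X|/(3d).
$$

To prove (c), let $n(v)$ be the number of crossing edges at $v$. Suppose that $[x,y]\in Z$ and $R(x,z)=1$. Prefixing the edge $[y,x]$ to a geodesic from $x$ to $z$ changes its parity. Thus exactly one of the pairs $(x,z)$ and $(y,z)$ has odd parity. That pair consists of distinct vertices, so it is an edge of $H$. Hence $n(x)+n(y)\ge N$. Choose one such $y$ for each $x\in X$ and sum. Each vertex appears at most $d+1$ times, so $N|X|\le2(d+1)|C(Z,X)|$, which proves (c).

Call a finite $J$-connected set $F$ **walled** if there are an intact wall $Z$ and a set $X\subseteq F\cap V(Z)$ such that $|X|\ge|F|/4$ and no vertex of $X$ has a $J$-neighbor in $V(Z)\setminus F$. The wall $Z$ may be infinite.

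**Lemma 3.5.** *If $p\ge p_0$, then a.s. each vertex lies in only finitely many walled sets.*

*Proof.* Fix $F$ with $|F|=n$. The set $C(Z,X)$ is determined by $X$ and the edges of $Z$ whose endpoints are within distance $k+2$ of $X$. For $Z$ and $X$ as in the definition, all these edges have both endpoints in $F$. There are therefore at most $2^n2^{dn/2}\le2^{dn}$ possibilities for $C(Z,X)$. By (c), each of them is entirely closed with probability at most $\exp(-p_0Nn/(12d))$.

A vertex lies in at most $D^{2n}$ sets that are $J$-connected and have size $n$. It thus lies in a walled set of size $n$ with probability at most $\beta^n$. This is summable by (3.6). ∎

Let $U=U(\omega)$ be the union of the sets $V(Z)$ over all *finite* intact walls $Z$.

**Lemma 3.6.** *If $p\ge p_0$, then any two distinct vertices are joined by a path of $G$ that avoids $U$ with probability at least $\theta^2$.*

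*Proof.* Let $F_0\subseteq U$ be finite and $J$-connected. By (b), for each $x\in F_0$ there is a finite intact wall $Z_x$ such that $V(Z_x)$ is $J$-connected and contains $x$. Put $F:=\bigcup_{x\in F_0}V(Z_x)$. The symmetric difference of a uniformly chosen subfamily of $(Z_x)_{x\in F_0}$ contains each edge of $\bigcup_xZ_x$ with probability $1/2$. By (a), there is consequently an intact wall $Z$ with
$$
V(Z)\subseteq F,\qquad|V(Z)|\ge|F|/2 . \tag{3.8}
$$
In particular, $F$ is walled. Lemma 3.5 now shows that a.s. all $J$-components of $U$ are finite. Taking $F_0$ to be a component, we see that each component $F$ carries an intact wall satisfying (3.8).

To compare $U$ with a product measure, we add independent noise, as in Liggett, Schonmann, and Stacey (1997). Let $Y$ contain each vertex independently with probability $\eta$. Fix $x$, and let $\mathcal E$ be an event that specifies $U\cup Y$ on a finite set not containing $x$. We claim that
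$$
\mathbf P[x\in U,\ \mathcal E]\le\eta\,\mathbf P[\mathcal E]. \tag{3.9}
$$

Fix a finite $J$-connected set $F\ni x$ and a wall $Z$ satisfying (3.8). Let $C$ be the set of edges that cross $Z$. By (c), $|C|\ge N|F|/(6d)$. Let $\mathcal E_{F,Z}$ be the event that $\mathcal E$ holds, $F$ is a component of $U$, and $Z$ is intact. Define
$$
\mathcal G:=\big\{(\omega,Y):\ (\omega\setminus C,\ Y\cup F)\in\mathcal E_{F,Z}\big\}.
$$
This event is independent of $\omega\cap C$ and of $Y\cap F$. On $\mathcal E_{F,Z}$, the set $C$ is closed and $\mathcal G$ holds. Hence
$$
\mathbf P[\mathcal E_{F,Z}]\le(1-p)^{|C|}\,\mathbf P[\mathcal G].
$$

Now suppose that $\mathcal G$ holds and $F\subseteq Y$. Write $\omega':=\omega\setminus C$. Clearly $U(\omega)\subseteq U(\omega')$. By (b), each vertex of $U(\omega')\setminus F$ lies on a finite wall $Z'$ that is intact for $\omega'$ and is contained in a component of $U(\omega')$ other than $F$. No edge of $H$ crosses both $Z$ and $Z'$, since these walls are at distance more than $k+2$. Thus $Z'$ is also intact for $\omega$. It follows that $U(\omega)\cup Y=U(\omega')\cup Y$, so $\mathcal E$ holds. Therefore
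$$
\eta^{|F|}\,\mathbf P[\mathcal G]\le\mathbf P[\mathcal E].
$$

Combine the last two inequalities and sum over $F$ and $Z$, counting as in Lemma 3.5. This gives
$$
\mathbf P[x\in U,\ \mathcal E]\le\mathbf P[\mathcal E]\sum_{n\ge1}(\beta/\eta)^n,
$$
and (3.9) follows from (3.6).

The event $\{x\in Y\}$ is independent of $\mathcal E$. So whenever $\mathbf P[\mathcal E]>0$, we have $\mathbf P[x\in U\cup Y\mid\mathcal E]\le2\eta$. Revealing the vertices one at a time, we conclude that $V\setminus U$ stochastically dominates Bernoulli site percolation with parameter $1-2\eta$.

This site percolation can be realized as follows. Open each half-edge of $G$ independently with probability $\sqrt q$, and retain a vertex if at least one of its $d$ half-edges is open. The edges with both halves open form Bernoulli($q$) bond percolation, and all their endpoints are retained. By Harris's inequality, two given vertices both lie in its unique infinite cluster with probability at least $\theta^2$. ∎

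*Proof of Theorem 3.1.* Put $p_*:=p_u(H)$, and realize all the configurations $\omega_p$ on $H$ as factors, as in §2. By (3.7), $\omega_{p_0}$ has infinite clusters, and hence so does $\omega_{p_*}$. It suffices to derive a contradiction from the assumption that $\omega_{p_*}$ has exactly one.

For $p\in[p_0,p_*]$, we attach each finite cluster to an infinite one. If the $\omega_p$-cluster of $x$ is infinite, put $b_p(x):=x$. Otherwise, let $v$ be the vertex of that cluster with the smallest value of $\lambda_0$. Let $b_p(x)$ be the vertex nearest to $v$ that lies in an infinite cluster of $\omega_{p_0}$, with ties broken by $\lambda_0$. Declare that $x\sim_py$ when $b_p(x)$ and $b_p(y)$ are connected in $\omega_p$. Each class of this equivalence relation is a union of $\omega_p$-clusters. The set
$$
W_p:=\{x:\ x\not\sim_py\text{ for some $G$-neighbor $y$ of }x\}
$$
is a factor.

We claim that $\mathbf P[o\in W_p]\to0$ as $p\uparrow p_*$. Any finite set of edges that is open at $p_*$ is open at all $p$ close enough to $p_*$. If the $\omega_{p_*}$-cluster of $x$ is finite, then it is also the $\omega_p$-cluster of $x$ for such $p$. If it is infinite, then by uniqueness it contains an infinite $\omega_{p_0}$-cluster, to which $x$ is already connected at such $p$. In both cases, $b_p(x)=b_{p_*}(x)$ eventually. By uniqueness again, $b_{p_*}(x)$ and $b_{p_*}(y)$ are joined by a finite path in $\omega_{p_*}$. Thus a.s. $x\sim_py$ eventually, which proves the claim.

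Fix $p\in[p_0,p_*)$ such that $W:=W_p$ satisfies $\mathbf P[o\in W]\le\epsilon_0$. Walls will now be called intact with respect to $\omega_p$. The edge boundary in $G$ of any union of classes is an intact wall $Z$ with $V(Z)\subseteq W$.

Suppose that $F\subseteq W$ is finite and $J$-connected, with $|\partial_WF|\le|F|/2$. Form a union of classes by tossing a fair coin for each class, and let $Z$ be its boundary. Each vertex of $W$ belongs to $V(Z)$ with probability at least $1/2$. For some outcome of the coins, the set
$$
X:=V(Z)\cap(F\setminus\partial_WF)
$$
therefore has at least $|F|/4$ elements. No vertex of $X$ has a $J$-neighbor in $W\setminus F$, so $F$ is walled. Lemmas 3.4 and 3.5 together now imply that a.s. all $J$-components of $W$ are finite.

Given $x\in W$, apply (b) to the boundary of the class of $x$. This produces a finite intact wall through $x$. Hence $W\subseteq U$ a.s. A path of $G$ that avoids $W$ stays in one class, so Lemma 3.6 gives
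$$
\mathbf P[x\sim_py]\ge\theta^2\qquad\text{for all }x,y .
$$

Choose $L$ with $\mathbf P[\operatorname{dist}(o,b_p(o))>L]\le\theta^2/4$. For all $x$ and $y$, the balls of radius $L$ about them are then connected in $\omega_p$ with probability at least $\theta^2/2$. If such a ball contains $m$ edges of $G$, then Harris's inequality gives
$$
\tau_p(x,y)\ge p^{2m}\theta^2/2
$$
on $H$. By Theorem 2.2, $\omega_p$ has a unique infinite cluster. This contradicts $p<p_u(H)$. ∎

**Example 3.7.** Let $G$ be any Cayley graph of a hyperbolic group with one end. Such a group is nonamenable and finitely presented, so $p_u(G)<1$. Let $R$ be the indicator that $\operatorname{dist}(x,y)\le k$. Then $N$ is the volume of a ball of radius $k$, and $H(R)$ joins all pairs of distinct vertices at distance at most $k+1$. The rapid decay inequality for hyperbolic groups (de la Harpe (1988)) gives constants $a$ and $s$ such that
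$$
\|R\|\le a(1+k)^s\sqrt N .
$$
Since $N$ grows exponentially in $k$, Theorem 3.1 applies for all large $k$. For the surface group, this is the assertion of Example 1.2.

## References

Angel, O. and Spinka, Y. (2019) Pairwise optimal coupling of multiple random variables, arXiv:1903.00632.

Babson, E. and Benjamini, I. (1999) Cut sets and normed cohomology with applications to percolation, *Proc. Amer. Math. Soc.* **127**, 589–597.

Benjamini, I. and Schramm, O. (1996) Percolation beyond $\mathbb Z^d$, many questions and a few answers, *Electron. Comm. Probab.* **1**, 71–82.

Benjamini, I. and Schramm, O. (2001) Percolation in the hyperbolic plane, *J. Amer. Math. Soc.* **14**, 487–507.

Csóka, E., Harangi, V., and Virág, B. (2020) Entropy and expansion, *Ann. Inst. H. Poincaré Probab. Statist.* **56**, 2428–2444.

Frączyk, M. (2025) Infinitesimal containment and sparse factors of iid, preprint.

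Gaboriau, D. and Tucker-Drob, R. (2016) Approximations of standard equivalence relations and Bernoulli percolation at $p_u$, *C. R. Math. Acad. Sci. Paris* **354**, 1114–1118.

Häggström, O. (1997) Infinite clusters in dependent automorphism invariant percolation on trees, *Ann. Probab.* **25**, 1423–1436.

de la Harpe, P. (1988) Groupes hyperboliques, algèbres d'opérateurs et un théorème de Jolissaint, *C. R. Acad. Sci. Paris Sér. I Math.* **307**, 771–774.

Hutchcroft, T. and Pan, M. (2024) Percolation at the uniqueness threshold via subgroup relativization, arXiv:2409.12283.

Liggett, T. M., Schonmann, R. H., and Stacey, A. M. (1997) Domination by product measures, *Ann. Probab.* **25**, 71–95.

Lyons, R. and Peres, Y. (2016) *Probability on Trees and Networks*. Cambridge University Press.

Lyons, R., Peres, Y., and Schramm, O. (2006) Minimal spanning forests, *Ann. Probab.* **34**, 1665–1692.

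Lyons, R. and Schramm, O. (1999a) Indistinguishability of percolation clusters, *Ann. Probab.* **27**, 1809–1836.

Lyons, R. and Schramm, O. (1999b) Stationary measures for random walks in a random environment with random scenery, *New York J. Math.* **5**, 107–113.

Newman, C. M. and Schulman, L. S. (1981) Infinite clusters in percolation models, *J. Statist. Phys.* **26**, 611–628.

Pak, I. and Smirnova-Nagnibeda, T. (2000) On non-uniqueness of percolation on nonamenable Cayley graphs, *C. R. Acad. Sci. Paris Sér. I Math.* **330**, 495–500.

Peres, Y. (2000) Percolation on nonamenable products at the uniqueness threshold, *Ann. Inst. H. Poincaré Probab. Statist.* **36**, 395–406.

Pete, G. and Timár, Á. (2022) The free uniform spanning forest is disconnected in some virtually free groups, depending on the generator set, *Ann. Probab.* **50**, 2218–2243.

Schonmann, R. H. (1999) Percolation in $\infty+1$ dimensions at the uniqueness threshold, in *Perplexing Problems in Probability*, Birkhäuser, Boston, 53–67.

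Thom, A. (2015) A remark about the spectral radius, *Int. Math. Res. Not.* **2015**, 2856–2864.
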